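# The exceptional parameters for category 𝒪 of a symplectic resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Braden, Licata, Proudfoot and Webster proved that category 𝒪 of a quantized conical symplectic resolution is highest weight under two generic hypotheses. We determine the set of parameters at which their theorem applies to both orientations of the torus. Its complement is a hyperplane arrangement, drawn from an explicit finite list. Off this arrangement, abelian localization holds in the chamber of the real part of the parameter. For every parameter, we prove that 𝒪 is extension-full, and that it has finite global dimension exactly when derived localization holds.

## 1. Introduction

### Setting

Let $\pi:X\to X_0$ be a conical symplectic resolution of dimension $2d$, in the sense of [BLPW]. The contracting torus $S$ scales the symplectic form with weight $n$. Let $T=\mathbb C^\times$ act in a Hamiltonian way, commuting with $S$, with finite fixed set $I$. Put $N=|I|$.

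Quantizations are parametrized by $\lambda\in P=H^2(X,\mathbb C)$. The section algebra $A_\lambda=\bigoplus A^i$ is $T$-graded, and the grading is $\operatorname{ad}\xi$ for a quantum moment map $\xi$. Let $\mathcal O^+_\lambda$ be the category $\mathcal O_a$ of [BLPW], and $\mathcal O^-_\lambda$ the same category for the inverse action of $T$. Their simple objects correspond to the simple modules over the finite-dimensional algebras
$$B^\pm_\lambda=A^0\Big/\sum_{i>0}A^{\mp i}A^{\pm i}.$$
In the *weight order*, $L<L'$ if the highest weight of $L'$ exceeds that of $L$ by a positive integer. For $\mathcal O^-$, use $-\xi$ in place of $\xi$.

Each $p\in I$ defines a character $\varphi_p^\pm(\lambda)$ of $B_\lambda^\pm$. Together they give a map $\varphi^\pm:B^\pm_\lambda\to\mathbb C^I$. By Lemma 2.1,
$$\kappa^\pm_p(\lambda):=\varphi^\pm_p(\lambda)(\xi)=c_p(\lambda)\mp\rho_p .$$
Here $\rho_p$ is half the sum of the positive weights of $T_pX$. The difference $c_p-c_q$ is the linear form on $P$ that sends the class of an equivariant line bundle to the difference of its weights at $p$ and $q$.

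Namikawa's walls divide $H^2(X,\mathbb R)$ into chambers. Each chamber $C$ is the ample cone of a resolution $X^C$ of $X_0$, for a suitable identification $H^2(X^C,\mathbb C)=P$. The *geometric order* on the fixed points of $X^C$ is generated by the relations $q\le p$ for $q$ in the closure of the attracting cell $X_p^+$.

### Previous results

The main structure theorem of [BLPW] is Theorem 5.12, with Corollary 5.13 and Losev's appendix. It assumes two conditions:

1. $\varphi^+$ is an isomorphism.
2. All higher $\operatorname{Ext}_{A_\lambda}$ groups from Verma modules to dual Verma modules vanish.

It concludes that $\mathcal O^+_\lambda$ is highest weight and that $D^b(\mathcal O_\lambda^+)\to D^b(A_\lambda\text{-mod})$ is fully faithful. The conditions are shown to hold generically.

Under a mild assumption on slices, Losev [L2] confined the exceptions to an unspecified finite union of hyperplanes. He notes in [L3, §1.4] that the method gives no estimate of their number.

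The strongest results I know are in [L3]. There $\Gamma$ is shown to be exact in the expected range, assuming a tilting generator with a line bundle summand and a convexity condition. Near parameters where $\Gamma$ is exact, the locus $B_\lambda^+\not\cong\mathbb C^N$ is shown to have codimension one. At such parameters off this locus, $\mathcal O_\lambda^+$ is highest weight. Full localization theorems are deduced for quiver varieties of finite and affine type A.

The equivalence of derived localization with $\operatorname{gldim}A_\lambda<\infty$ is conjectured in [L3, §1.3]. It is known for suitable Hamiltonian reductions [MN] and under the tilting hypothesis.

### New results

Theorems A–C need no further hypothesis on $X$. Define
$$\Sigma=\{\lambda\in P:\ \varphi^\epsilon_p(\lambda)=\varphi^\epsilon_q(\lambda)\text{ for some sign }\epsilon\text{ and some }p\ne q\}.$$

**Theorem A.**

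1. The following are equivalent:
   - (a) $\lambda\notin\Sigma$.
   - (b) $\mathcal O_\lambda^+$ and $\mathcal O^-_\lambda$ are highest weight for the weight order.
   - (c) Both hypotheses of [BLPW, Theorem 5.12] hold for both orientations of $T$.
2. $\Sigma$ is a union of at most $N(N-1)$ hyperplanes. Each is parallel to a wall and has the form
$$c_p(\lambda)-c_q(\lambda)=\pm(\rho_p-\rho_q),\qquad c_p\ne c_q .$$
3. If $\lambda\notin\Sigma$ and $\operatorname{Re}\lambda\in\overline C$, then abelian localization holds at $\lambda$ on $X^C$.

**Theorem B.** Suppose that $\kappa_p^+(\lambda)-\kappa_q^+(\lambda)\notin\mathbb Z_{\le0}$ whenever $q<p$ on $X^C$. Then abelian localization holds at $\lambda$ on $X^C$. Moreover, both hypotheses of [BLPW, Theorem 5.12] hold, so $\mathcal O^+_\lambda$ is highest weight.

**Theorem C.** Let $\lambda$ be arbitrary.

1. The functor $D^b(\mathcal O^+_\lambda)\to D^b(A_\lambda\text{-mod})$ is fully faithful.
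2. The following are equivalent:
   - (a) $\mathcal O^+_\lambda$ has finite global dimension.
   - (b) $A_\lambda$ has finite global dimension.
   - (c) Derived localization holds at $\lambda$.

The equivalence of (b) and (c) holds even if $X$ has no $T$-action.

**Corollary D.** Suppose that the fixed scheme $X_0^T$ has length $N$. Then the following are equivalent:

- $\mathcal O_\lambda^+$ is highest weight for some order.
- $A_\lambda$ has finite global dimension.
- Abelian localization holds at $\lambda$ on some $X^C$.
- $\lambda\notin\Sigma$.

The length condition is the numerical part of Hikita's conjecture. It holds in the cases of [Hi, KS] for sufficiently generic $T$, but it can fail [HKM]. Without it, I prove only that $\Sigma$ contains the locus of infinite global dimension. I also do not prove in general that one sign suffices in Theorem A.

**Examples.** For $T^*(G/B)$, the number $\rho_p$ is independent of $p$. So Theorem A recovers the Beilinson–Bernstein theorem for regular $\lambda$ with dominant real part.

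For $T^*\mathbb P^m$, let $\mathcal O(1)$ have weights $b_0<\dots<b_m$. Then
$$\kappa^+_{p+1}-\kappa^+_p=(b_{p+1}-b_p)\left(\lambda-\tfrac{2p+1-m}2\right).$$
The zeros are exactly the singular twists $\mathcal O(-m),\dots,\mathcal O(-1)$.

**Method.** Highest weights $c_p-\rho_p$ and lowest weights $c_p+\rho_p$ each filter the derived category of $\mathcal O^+$, independently of the resolution. Intersecting the two filtrations cancels $\rho_p$ and leaves the order defined by $\operatorname{Re}\lambda$. A comparison of $X^C$ with $X^{-C}$ then forces localization (§7).

## 2. Preliminaries

Fix a chamber $C$ and write $X=X^C$ and $A=A_\lambda$. We usually omit the sign $+$. Every statement has a mirror image for the sign $-$.

We write $M_\mu$ for a generalized $\xi$-eigenspace and $\langle\cdots\rangle$ for the thick subcategory generated by a set of objects. A module with finite-dimensional weight spaces and weights bounded above has finite length and lies in $\mathcal O$. Indeed, only finitely many highest weights can occur, because $B_\lambda$ is finite-dimensional.

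### Results used

**(F1)** [N; BPW, §§2–3; L1, §2; BLPW, §§6.2, 8.1, 10.3]. The universal deformation $X_P\to P$ has affine fibre over $\zeta$ exactly when $\zeta$ lies on no complexified wall. Its $T$-fixed locus consists of $N$ disjoint sections $\zeta\mapsto p_\zeta$. It has a canonical equivariant quantization. The section algebra $A_P\ni\xi$ is a $T$-graded $\mathbb C[P]$-algebra, independent of $C$, with fibres $A_\lambda$. The opposite of the quantization of period $\lambda$ has period $-\lambda$.

**(F2)** [BPW, §§4–6; L4, §2.2; BLPW, §§2.6, 3.3]. A line bundle of class $\chi$ quantizes to an invertible bimodule. Tensoring with it is a support-preserving equivalence $\operatorname{Coh}(\lambda)\simeq\operatorname{Coh}(\lambda+\chi)$ between categories of good modules.

Let $\lambda'=\lambda+k\chi$ with $\chi$ ample and $k\gg0$. Then localization holds at $\lambda'$, and $A'=A_{\lambda'}$ has finite global dimension. Let $E$ be the $(A',A)$-bimodule of sections of the quantized line bundle. It is finitely generated on each side. Under $\operatorname{Coh}(\lambda)\simeq A'\text{-mod}$,
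$$R\Gamma=\operatorname{RHom}_{A'}(E,-),\qquad L\mathrm{Loc}=E\otimes^L_A-,\qquad R\Gamma\circ L\mathrm{Loc}\cong\mathrm{id}.$$
On cohomology objects, both functors preserve finite generation and the categories 𝒪.

**(F3)** [BLPW, 5.17, 5.21, 5.22, 6.4, 6.7]. Geometric category 𝒪, denoted $\mathcal G\subset\operatorname{Coh}(\lambda)$, is highest weight for the geometric order. The functor $D^b(\mathcal G)\to D^b(\operatorname{Coh}(\lambda))$ is fully faithful.

Write $\Lambda_p,\Delta_p,\nabla_p,\Pi_p$ for the simple, standard, costandard and indecomposable projective objects. Translation preserves them, and $[\Delta_p]=[\nabla_p]$. The support of $\nabla_p$ contains $X_p^+$ and lies in $\bigcup_{q\le p}X_q^+$. For $k\gg0$, the $A'$-module corresponding to $\nabla_p$ is the Fock module $\Theta_p(\lambda')$ defined below.

We also use two standard facts about highest weight categories.

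**(H1)** $\operatorname{RHom}(\nabla_p,\nabla_q)=0=\operatorname{RHom}(\Delta_q,\Delta_p)$ unless $q\le p$. Every $M\in D^b(\mathcal G)$ is an iterated extension of the objects $\operatorname{RHom}(\Delta_p,M)\otimes\nabla_p$. Thus $M\in\langle\nabla_p:p\in U\rangle$ if and only if $\operatorname{RHom}(\Delta_q,M)=0$ for all $q\notin U$. The dual statements also hold.

**(H2)** $[\nabla_p:\Lambda_q]=(\Pi_q:\Delta_p)$. If this number is nonzero, there is a chain $q=r_0,\dots,r_j=p$ with every $\operatorname{Ext}^1(\Delta_{r_i},\Delta_{r_{i+1}})\neq0$. Otherwise, the standard factors not reachable from $q$ could be moved to a nonzero quotient of $\Pi_q$, whose head is $\Lambda_q$.

### Fock modules

By the equivariant formal Darboux theorem, the completed stalk at $p$ of the universal quantization is a completed Weyl algebra $W$ over $\mathbb C[[P,\hbar]]$. It has $S\times T$-homogeneous generators $x_i,y_i$, of $T$-weights $a_i>0$ and $-a_i$, with $[x_i,y_j]=\delta_{ij}\hbar$. Put
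$$\widehat\Theta^+=W\Big/\sum Wx_i,\qquad \widehat\Theta^-=W\Big/\sum Wy_i .$$
These left ideals are generated by all elements of positive, respectively negative, weight. So they do not depend on the coordinates.

Take $S\times T$-finite vectors and set $\hbar=1$. This gives $A_P$-modules $\mathbb C[P][y]$ and $\mathbb C[P][x]$. Their fibres are the *Fock modules* $\Theta^\pm_p(\lambda)\in\mathcal O^\pm_\lambda$ of [BLPW, §5.3].

The vacuum vector spans the extreme weight space, and $A^0$ acts on it by $\varphi_p^\pm(\lambda)$. In particular, these characters depend polynomially on $\lambda$. We have
$$\operatorname{ch}\Theta_p^\pm=z^{\kappa_p^\pm}\prod_{i=1}^d(1-z^{\mp a_i})^{-1}.$$

**Lemma 2.1.**

1. Under $A_\lambda^{\mathrm{op}}\cong A_{-\lambda}$, the restricted dual of $\Theta^\pm_p(\lambda)$ is $\Theta_p^\mp(-\lambda)$.
2. We have $\kappa_p^\pm=c_p\mp\rho_p$, with $c_p$ affine and $c_p-c_q$ as in §1. If $q<p$, then $c_q(\eta)<c_p(\eta)$ for all $\eta\in C$.
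3. For $a\in A^0$, put $t_p^\pm(a)=\sum_\mu\operatorname{tr}(a|\Theta^\pm_{p,\mu})z^\mu$. After division by $z^{\kappa_p^+}$, the series $t^+_p(a)$ and $(-1)^dt_p^-(a)$ are the expansions at $\infty$ and $0$ of one rational function.

*Proof.* (1) The restricted dual of $\Theta_p^+$ is the right Fock module whose vacuum is killed by the $y_i$. The other sign is the same.

(2) In $W$ we have $\hbar\xi=-\sum a_iy_ix_i+\ell$, where $\ell$ is central of $S$-weight $n$, hence linear in $(\lambda,\hbar)$. So $\kappa^+_p$ is affine, and $\kappa_p^-=\kappa_p^++2\rho_p$. Define $c_p$ to be their mean.

Consider the quantization of an equivariant line bundle $L$ of class $\chi$. The operator $u\mapsto\xi u-u\xi$ differs from the $T$-grading by a scalar. The completed stalk at $p$ is free of rank one on each side, on a generator of weight $\operatorname{wt}L_p$. Tensoring with this generator takes vacuum to vacuum. Hence
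$$c_p(\lambda+\chi)-c_p(\lambda)=\operatorname{wt}L_p+\text{const},$$
with a constant independent of $p$.

At $\lambda=0$, the anti-automorphism in (1) preserves the grading, so it takes $\xi$ to $-\xi$ plus a scalar. By (1), $\kappa_p^+(0)+\kappa_p^-(0)$ is then independent of $p$. So $c_p-c_q$ is linear and has the stated values.

Now let $q\ne p$ lie in $\overline{X^+_p}$, and let $L$ be ample. Some power of $L$ has a homogeneous section that vanishes at $p$ but not at $q$. Its restriction to $X_p^+$ is nonzero. Functions on $X_p^+$ vanishing at $p$ have negative weights, so $\operatorname{wt}L_q<\operatorname{wt}L_p$. Every $\eta\in C$ is a positive combination of ample classes, which gives the inequality.

(3) Expand a homogeneous lift of $a$ in the monomials $y^\alpha x^\beta$. Only those with $\alpha=\beta$ contribute to the trace. There are finitely many of these, because $y^\alpha x^\alpha$ has $S$-weight $n|\alpha|$.

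So there is a polynomial $f$ such that the diagonal entry of $a$ at $y^\alpha\in\Theta^+$ is $f(\alpha)$, and that at $x^\beta\in\Theta^-$ is $f(-\mathbf 1-\beta)$. The claim follows because $\sum_{j\ge0}j^ku^j$ and $-\sum_{j<0}j^ku^j$ expand the same rational function. ∎

**Lemma 2.2.**

1. For every $\lambda$, we have $R\Gamma(\nabla_p)=\Theta_p(\lambda)$, in degree zero.
2. Let $M$ be a finitely generated graded $A'$-module. Let $\gamma_p(z)\in\mathbb Z[z^{\pm1}]$ be the restriction to $p$ of $[\operatorname{gr}\mathrm{Loc}\,M]\in K^T(X)$. Then
$$\sum_i(-1)^i\operatorname{ch}\operatorname{Ext}^i_{A'}(M,\Theta_p^\pm(\lambda'))=\gamma_p(z^{-1})\operatorname{ch}\Theta_p^\pm(\lambda').$$

*Proof.* Specialize $W$ at $\lambda'$ and adjoin $\hbar^{1/n}$. Let $K_\bullet$ be an equivariant resolution of a Rees module of $M$ by finite free modules. Localization at $\lambda'$ and completion are exact. So after inverting $\hbar$, the complex $W\otimes K_\bullet$ resolves the completed stalk of $\mathrm{Loc}\,M$ at $p$.

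Map $K_\bullet$ into the $S\times T$-finite part of $\widehat\Theta^\pm$. In each $T$-degree this gives a complex of finite free $S$-graded $\mathbb C[\hbar^{1/n}]$-modules. Its fibre at $\hbar^{1/n}=1$ computes that degree of $\operatorname{Ext}_{A'}(M,\Theta^\pm_p)$. Its completion is that degree of $\operatorname{Hom}_W(W\otimes K_\bullet,\widehat\Theta^\pm)$.

Hence these Ext groups can be computed from any equivariant free resolution of the completed stalk, by inverting $\hbar$ and taking $S$-invariants.

For (1), take $M=E$. Its stalk is free of rank one and carries $\widehat\Theta(\lambda)$ to $\widehat\Theta(\lambda')$. So $\operatorname{RHom}_{A'}(E,\Theta_p(\lambda'))=\Theta_p(\lambda)$, compatibly with the right action of $A$ on $E$. Now apply (F2) and (F3).

For (2), take the minimal free resolution of a lattice in the stalk. It is finite, and modulo $\hbar^{1/n}$ it resolves the completed stalk of $\operatorname{gr}\mathrm{Loc}\,M$. ∎

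## 3. Projectives at an arbitrary parameter

**Proposition 3.1.** For each $\mu\in\mathbb C$ there is a standardly filtered object $\mathcal P_\mu\in\mathcal G$, with $(\mathcal P_\mu:\Delta_p)=\dim\Theta_{p,\mu}$, such that:

1. $\operatorname{Hom}(\mathcal P_\mu,M[i])=H^i(R\Gamma M)_\mu$ for every bounded-above complex $M$ with cohomology in $\mathcal G$.
2. $Q_\mu:=R\Gamma\mathcal P_\mu$ lies in degree zero, and $L\mathrm{Loc}\,Q_\mu=\mathcal P_\mu$.
3. $\operatorname{RHom}_A(Q_\mu,M)=M_\mu$ for $M\in\mathcal O_\lambda$.
4. $\operatorname{Ext}^{>0}(\mathcal P_\mu,\mathcal P_{\mu'})=0$ for all $\mu'$.

*Proof.* The functor $\Gamma(-)_\mu$ on the finite category $\mathcal G$ is left exact, so it is represented by an object $\mathcal P_\mu$. Injectives of $\mathcal G$ are costandardly filtered, hence $\Gamma$-acyclic by Lemma 2.2. Thus $\operatorname{Ext}^i(\mathcal P_\mu,-)=R^i\Gamma(-)_\mu$ on $\mathcal G$. Evaluating on the $\nabla_p$ gives the standard filtration and its multiplicities.

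The universal section of $\mathcal P_\mu$ defines the comparison map in (1). Both sides have finite cohomological amplitude, so (1) follows by truncation.

Put $Q=R\Gamma\mathcal P_\mu$, and let $K$ be the cone of the counit $L\mathrm{Loc}\,Q\to\mathcal P_\mu$. Then $R\Gamma K=0$. So $\operatorname{RHom}(\mathcal P_\mu,K)=0$ by (1), and $\operatorname{RHom}(L\mathrm{Loc}\,Q,K)=0$ by adjunction. Hence $\operatorname{Hom}(K,K)=0$, and $K=0$.

For $M\in\mathcal O_\lambda$ we now get
$$\operatorname{RHom}_A(Q,M)=\operatorname{RHom}(\mathcal P_\mu,L\mathrm{Loc}\,M)=M_\mu .$$
The complex $Q$ lies in degrees $\ge0$. If its top cohomology were in degree $j>0$, then $\operatorname{Ext}^{-j}_A(Q,H^jQ)\ne0$, contradicting this formula. This proves (2) and (3). Statement (4) follows from (1) and (2). ∎

**Proof of Theorem C(1).** By (3), the $Q_\mu$ are projective in $\mathcal O_\lambda$ and generate it. They have no higher $\operatorname{Ext}_A$ into $\mathcal O_\lambda$. So resolutions by them compute both $\operatorname{Ext}_{\mathcal O}$ and $\operatorname{Ext}_A$. ∎

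The projective cover $Q_L$ of a simple module $L\in\mathcal O_\lambda$ is a summand of some $Q_\mu$. Therefore $\mathcal P_L:=L\mathrm{Loc}\,Q_L$ is standardly filtered, and
$$(\mathcal P_L:\Delta_p)=[\Theta_p:L].\tag{3.1}$$

## 4. Category 𝒪 detects bimodules

We need a version of Duflo's theorem for the algebra $A'$ of (F2). For algebras with a triangular structure, such a theorem is due to Ginzburg [Gi].

**Proposition 4.1.** Every prime ideal of $A'$ is the annihilator of a simple object of $\mathcal O_{\lambda'}$.

*Proof.* Write $V(-)$ for associated varieties. Let $J$ be any proper ideal and put $\mathcal M=\mathrm{Loc}(A'/J)$. Since localization holds, $\pi(\operatorname{supp}\mathcal M)=V(A'/J)$.

*Step 1. If $Z$ is a component of $\operatorname{supp}\mathcal M$ of codimension $e$, then the general fibre of $Z\to\pi(Z)$ has dimension $e$.*

The variety $Z$ is coisotropic by Gabber's theorem [Ga]. Since $J$ is two-sided, Hamiltonian vector fields of global functions are tangent to $Z$. So at a general point, the $e$-dimensional space $(T_zZ)^\perp\subset T_zZ$ is killed by $d\pi$. The general fibre therefore has dimension at least $e$. The opposite inequality holds because $\pi$ is semismall [K]. In particular, $\dim\pi(Z)=2d-2e$.

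*Step 2. If $L\in\mathcal O_{\lambda'}$ is killed by $J$, then $2\dim V(L)\le\dim V(A'/J)$.*

The preimage of $V(L)$ lies in the union of the attracting cells, which has dimension $d$. Every fibre of $Z\to\pi(Z)$ has dimension at least $e$. Hence $\dim(V(L)\cap\pi(Z))\le d-e=\frac12\dim\pi(Z)$. The sets $\pi(Z)$ cover $V(L)$.

*Step 3. Equality holds for some simple $L$ killed by $J$.*

Let $e$ be the codimension of $\operatorname{supp}\mathcal M$, so that $\dim V(A'/J)=2d-2e$. Let $\mathbf Z$ be the codimension-$e$ cycle of $\operatorname{gr}\mathcal M$. We first show that its class in $H^{2e}(X,\mathbb Q)$ is nonzero.

Choose a component $Z$ of $\mathbf Z$, a general point $v\in\pi(Z)$, and a small transversal slice $Y$ to $\pi(Z)$ at $v$. The restriction of $\mathbf Z$ to $\pi^{-1}(Y)$ is a nonzero combination of $e$-dimensional components of $\pi^{-1}(v)$. For a semismall resolution, the intersection form on these components is nondegenerate [dCM]. So the class is nonzero.

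The cohomology of $X$ is even [BLPW, 3.1], so $H_T^*(X,\mathbb Q)$ injects into $H^*_T(I,\mathbb Q)$. The class of $\mathbf Z$ is the leading term of the equivariant Chern character of $\operatorname{gr}\mathcal M$. Hence, for some $p$, the Laurent polynomial $\gamma_p$ of Lemma 2.2 vanishes at $z=1$ to order exactly $e$.

The groups $\operatorname{Ext}^i_{A'}(A'/J,\Theta_p)$ are left $A'/J$-modules through right multiplication on $A'/J$. Their grading is their $\xi$-weight grading. Indeed, $\xi-\deg$ is a natural endomorphism of graded modules, and on $A'/J$ it is right multiplication by $\xi$. Their weight spaces are finite-dimensional and their weights are bounded above, so they lie in $\mathcal O_{\lambda'}$.

By Lemma 2.2, their alternating character has a pole of order $d-e$ at $z=1$. The pole order of $\operatorname{ch}L$ is at most $\dim V(L)$. So some composition factor $L$ has $\dim V(L)\ge d-e$.

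*Step 4.* Let $J$ be prime, take $L$ as in Step 3, and put $J'=\operatorname{Ann}L\supset J$. Step 2 for $J'$ gives $\dim V(A'/J')\ge\dim V(A'/J)$. A proper quotient of the prime Noetherian algebra $A'/J$ has smaller Gelfand–Kirillov dimension [BK]. So $J'=J$. ∎

**Corollary 4.2.** Let $M\ne0$ be an $(R,A')$-bimodule, finitely generated on each side. Then $M\otimes_{A'}L\ne0$ for some simple $L\in\mathcal O_{\lambda'}$.

*Proof.* Passing to a quotient, we may assume that $M$ is a simple bimodule. Its right annihilator $J$ is then prime.

The $A'/J$-torsion submodule is a sub-bimodule. If it were all of $M$, one regular element would kill a finite set of left generators, and hence all of $M$. So $M$ is torsion-free. A finitely generated torsion-free module over a prime Noetherian ring embeds in a free module [GW, Ch. 7]. Thus there is a nonzero right-linear map $f:M\to A'/J$.

Choose a simple $L$ with annihilator $J$. Then $m\otimes l\mapsto f(m)l$ is nonzero. ∎

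**Corollary 4.3.** If $R^{>0}\Gamma$ vanishes on $\mathcal G$ and $\Gamma$ kills no simple object of $\mathcal G$, then abelian localization holds at $\lambda$.

*Proof.* Let $i$ be the projective dimension of $E$ over $A'$. The bimodule $M=\operatorname{Ext}_{A'}^i(E,A')$ is nonzero and finitely generated on each side. Moreover $R^i\Gamma=M\otimes_{A'}-$. By Corollary 4.2, $i=0$.

If the trace ideal of the projective module $E$ were proper, it would kill a simple $L\in\mathcal O_{\lambda'}$, by Proposition 4.1. Then $\operatorname{Hom}(E,L)=0$, contrary to the hypothesis. So $E$ is a projective generator with endomorphism ring $A^{\mathrm{op}}$. ∎

## 5. Proof of Theorem C(2)

The splitting argument in this section is the Calabi–Yau trick used in [BMR] and [MN].

**Lemma 5.1.** If $K\in D^b(\operatorname{Coh}(\lambda))$ and $R\Gamma K=0$, then $\operatorname{RHom}(K,L\mathrm{Loc}\,M)=0$ for all $M\in D^-(A\text{-mod})$.

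*Proof.* Put $\mathcal A=\mathrm{Loc}\,A$. We claim that for every bounded complex $K$, the natural map
$$\operatorname{RHom}(K,\mathcal A)\to\operatorname{RHom}_A(R\Gamma K,A)$$
is an isomorphism. It suffices to check this for the generator $K$ that corresponds to $A'$. This object quantizes $L^{-1}$ for an ample line bundle $L$. The left side is then $E$, and $\operatorname{gr}E=\Gamma(L)=R\Gamma(L)$.

Represent $R\Gamma K$ and $R\Gamma\mathcal A=A$ by Čech complexes, which have complete filtrations. Resolve the first by a bounded-above complex of finite free filtered $A$-modules, lifting a resolution of its associated graded. Our map becomes a map of complete filtered complexes. Its associated graded is
$$R\Gamma(L)\to\operatorname{RHom}_{\mathbb C[X]}(R\Gamma(L^{-1}),\mathbb C[X]).$$
This is an isomorphism by Grothendieck duality, because $\pi^!\mathcal O_{X_0}=\mathcal O_X$ and $R\pi_*\mathcal O_X=\mathcal O_{X_0}$. The claim follows.

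Thus $R\Gamma K=0$ implies $\operatorname{RHom}(K,\mathcal A)=0$. The functor $\operatorname{RHom}(K,-)$ has finite amplitude, so we conclude by taking a free resolution of $M$. ∎

The implication (c)⇒(b) is standard [L3, §1.3]. The implication (b)⇒(a) follows from Theorem C(1).

For the converses, let $\mathbf K$ be the cone of
$$E\otimes_A^L\operatorname{RHom}_{A'}(E,A')\to A'.$$
It is a bounded-above complex of $A'$-bimodules whose cohomology is finitely generated on each side. For bounded $M$, the cone of the counit $L\mathrm{Loc}\,R\Gamma M\to M$ is $\mathbf K\otimes^L M$. We must show that $\mathbf K=0$.

Suppose that $M$ is indecomposable, $R\Gamma M\ne0$, and $L\mathrm{Loc}\,R\Gamma M$ is bounded. By Lemma 5.1, the counit triangle splits. Hence $\mathbf K\otimes^LM=0$.

Under (b), this applies to $M=A'$, which is a domain and has $\operatorname{RHom}(E,A')\ne0$. So $\mathbf K=0$. This argument does not use $T$.

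Under (a), it applies to each $\nabla_p$: the module $\Theta_p$ has a finite projective resolution in $\mathcal O_\lambda$, so $L\mathrm{Loc}\,\Theta_p$ is bounded by Proposition 3.1. Hence $\mathbf K\otimes^LL=0$ for every $L\in\mathcal O_{\lambda'}$. Corollary 4.2, applied to the top cohomology of $\mathbf K$, gives $\mathbf K=0$. ∎

## 6. Dominant parameters

**Lemma 6.1.** Suppose that $\mathcal O_\lambda$ is highest weight for the weight order. Then $B_\lambda$ is semisimple, and the standard and costandard objects are the Verma and dual Verma modules.

*Proof.* Let $B(\mu)$ be the generalized $\mu$-eigenspace of the central element $\xi\in B_\lambda$. Consider the subcategory of modules with weights in $\mu-\mathbb Z_{\ge0}$. On it, $A\otimes_{A^{\ge0}}B(\mu)$ represents the exact functor $M\mapsto M_\mu$.

The simples $L$ of highest weight $\mu$ are maximal in this subcategory, so their projective covers there are the standard objects $\Delta(L)$. Thus
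$$A\otimes_{A^{\ge0}}B(\mu)\cong\bigoplus_L\Delta(L)^{\oplus\dim L_\mu}.$$
Since $\Delta(L)_\mu=L_\mu$, we get $\dim B(\mu)=\sum_L(\dim L_\mu)^2$. So $B(\mu)$ is semisimple, and the $\Delta(L)$ are the Verma modules.

The dual Verma module of a simple $B(\mu)$-module $\sigma$ represents the exact functor $M\mapsto\operatorname{Hom}_{B(\mu)}(M_\mu,\sigma)$ on the same subcategory. It is therefore costandard. ∎

Let $\prec_\lambda$ be the partial order on $I$ generated by the relations $q\preceq_\lambda p$ for $[\nabla_p:\Lambda_q]\ne0$. It is contained in the geometric order and is unchanged by translation. By (F3) and (H2), $\mathcal G$ is highest weight for $\prec_\lambda$.

If $q\prec_\lambda p$, then $\kappa_p(\lambda)-\kappa_q(\lambda)\in\mathbb Z$. This holds at $\lambda'$, where $\nabla_p=\Theta_p$, and translation changes the difference by an integer.

Call $\lambda$ **dominant** for $(C,+)$ if this integer is positive whenever $q\prec_\lambda p$. Dominance for $(C,-)$ is defined by inverting $T$. The hypothesis of Theorem B implies dominance, so the next result proves that theorem.

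**Proposition 6.2.** Let $\lambda$ be dominant for $(C,+)$. Then abelian localization holds on $X^C$, and $\mathcal O_\lambda$ is highest weight for the weight order. Moreover, both hypotheses of [BLPW, Theorem 5.12] hold.

*Proof.* The standard factors $\Delta_p$ of $\mathcal P_\mu$ satisfy $\kappa_p\in\mu+\mathbb Z_{\ge0}$. We first observe:

$(*)$ If $\mathcal P_{\kappa_q}$ is projective, then it has $\Pi_q$ as a summand.

Indeed, it contains $\Delta_q$, so it has a summand $\Pi_r$ with $r\preceq q$. If $r\ne q$, dominance gives $\kappa_r-\kappa_q<0$. Then $\Delta_r$ cannot occur in $\mathcal P_{\kappa_q}$, a contradiction.

We show that $\mathcal P_\mu$ is projective, by descending induction in each class modulo $\mathbb Z$. It is zero for $\operatorname{Re}\mu\gg0$. Put $U=\{q:\kappa_q\in\mu+\mathbb Z_{>0}\}$. By induction, $(*)$ and Proposition 3.1(4),
$$\operatorname{Ext}^{>0}(\mathcal P_\mu,\Pi_q)=0\qquad(q\in U).$$

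Cover each standard factor $\Delta_p$ of $\mathcal P_\mu$ by $\Pi_p$. This gives a surjection from a projective object onto $\mathcal P_\mu$. By dominance, its kernel $K$ is filtered by objects $\Delta_q$ with $q\in U$. Also by dominance, $K$ has a finite resolution by sums of $\Pi_q$ with $q\in U$. Hence $\operatorname{Ext}^1(\mathcal P_\mu,K)=0$, and the surjection splits.

So $R^{>0}\Gamma=0$ on $\mathcal G$. By $(*)$, the submodule $\Gamma(\Lambda_q)\subset\Theta_q$ contains the vacuum. Corollary 4.3 gives localization.

The simple module $\Gamma(\Lambda_q)$ has highest weight space $\varphi_q(\lambda)$. So these $N$ characters are distinct, and they exhaust the simple $B_\lambda$-modules. By dominance, the weight order refines $\prec_\lambda$. Lemma 6.1 now shows that $\varphi$ is an isomorphism. Together with Theorem C(1), it also gives the Ext vanishing. ∎

**Lemma 6.3.** If $B_\lambda$ is semisimple, then the $\varphi_p(\lambda)$ are distinct.

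*Proof.* Form $B_P$ from $A_P$ in the same way as $B_\lambda$. It is finite over $\mathbb C[P]$. The homomorphisms $\varphi_p:B_P\to\mathbb C[P]$ are distinct, since their specializations at a dominant parameter are distinct.

Suppose that $\varphi_p(\lambda)=\varphi_q(\lambda)$. Let $R$ be the completion of $\mathbb C[P]$ at $\lambda$, and lift the central idempotent of this character to an idempotent $e\in B_R=B_P\otimes R$. Then $\varphi_p(e)=\varphi_q(e)=1$. By Nakayama's lemma, $eB_Re=Re$. Hence
$$\varphi_p(b)=\varphi_p(ebe)=\varphi_q(ebe)=\varphi_q(b)$$
for all $b$. So $p=q$. ∎

**Lemma 6.4.** The fixed points of the various $X^C$ can be labelled by $I$ so that $\varphi_p^\pm$, and hence $\kappa_p^\pm$ and $c_p$, do not depend on $C$.

*Proof.* For very general $\lambda$, no difference $\kappa_p-\kappa_q$ with $q<p$ is an integer, in any chamber. Then $\prec_\lambda$ is trivial and $\lambda$ is dominant. By Proposition 6.2, the Fock modules $\Theta^+_p$ of each chamber are exactly the simple objects of $\mathcal O_\lambda^+$.

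This gives a bijection between the fixed sets of any two chambers. One bijection occurs for a Zariski dense set of $\lambda$. Traces on each $T$-degree are polynomial in $\lambda$, so this bijection matches the series $t_p^+$ identically. By Lemma 2.1(3), it also matches the $t^-_p$. The leading terms of these series are the $\varphi_p^\pm$. ∎

We use this labelling from now on, and write $\Theta_p^{C,\pm}$ for the Fock modules of $X^C$.

## 7. Averaging highest and lowest weights

Write $p\sim q$ if $c_p=c_q$ identically. By Lemma 2.1, distinct equivalent points are incomparable in every geometric order. Call $\eta\in C$ *generic* if $c_p(\eta)=c_q(\eta)$ implies $p\sim q$.

Define $\Sigma'\subset\Sigma$ in the same way as $\Sigma$, but using only pairs $p\not\sim q$. By Lemma 2.1(1), $\Sigma'=-\Sigma'$. **Throughout this section, $\lambda\notin\Sigma'$.**

Define two preorders on $I$ by
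$$q\trianglelefteq^\pm p\iff \pm\big(\kappa_p^\pm(\lambda)-\kappa_q^\pm(\lambda)\big)\in\mathbb Z_{>0}\quad\text{or}\quad\varphi^\pm_q(\lambda)=\varphi^\pm_p(\lambda).$$
Let $\mathcal D^\pm\subset D^b(A\text{-mod})$ be the thick subcategory generated by the projectives of $\mathcal O^\pm_\lambda$.

**Lemma 7.1.** For every chamber $C$, the functor $R\Gamma:D^b(\mathcal G^\pm)\to\mathcal D^\pm$ is an equivalence, with inverse $L\mathrm{Loc}$. If $U\subset I$ is downward closed for $\trianglelefteq^\pm$, then $\langle\Theta_p^{C,\pm}:p\in U\rangle$ does not depend on $C$.

*Proof.* Take the sign $+$. Let $Q_q$ be the projective cover of the simple module with highest weight space $\varphi_q(\lambda)$, and put $\mathcal P_q=L\mathrm{Loc}\,Q_q$. By (3.1), $\mathcal P_q$ contains $\Delta_q$, and all its standard factors $\Delta_r$ satisfy $q\trianglelefteq r$. We claim that
$$\langle\mathcal P_q:q\notin U\rangle=\langle\Delta_q:q\notin U\rangle.\tag{7.1}$$

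The inclusion $\subset$ is clear. For the other, use descending induction on $\operatorname{Re}\kappa_q$. Arrange the standard filtration of $\mathcal P_q$ in layers, according to the value of $c_r(\eta)$ for a generic $\eta\in C$.

The layer of value $c_q(\eta)$ is a direct sum of standards, one of which is $\Delta_q$. A factor $\Delta_r$ in any other layer has $r\not\sim q$. Since $\lambda\notin\Sigma'$, it has $\kappa_r-\kappa_q\in\mathbb Z_{>0}$, so it lies in the left side by induction. Hence the layer of $q$, and its summand $\Delta_q$, lie in the left side too.

Taking $U=\emptyset$ shows that the $\mathcal P_q$ generate $D^b(\mathcal G)$. Proposition 3.1 then gives the equivalence. Taking right orthogonals in (7.1) and using (H1), we get
$$\langle\Theta^{C}_p:p\in U\rangle=\{M\in\mathcal D^+:\operatorname{RHom}_A(Q_q,M)=0\text{ for all }q\notin U\}.$$
The right side does not involve $C$. ∎

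The next lemma is related to Losev's Ringel duality between the geometric categories for the two signs [L1].

**Lemma 7.2.** $\operatorname{RHom}_A(\Theta_p^{C,+},\Theta_q^{C,-})\ne0$ if and only if $p=q$.

*Proof.* By Lemma 7.1 and adjunction, this complex is $\operatorname{RHom}(\nabla^+_p,\nabla_q^-)$. If it is nonzero, the two supports meet. Their intersection is closed and $T$-stable, and it lies in the attracting set. So it contains a fixed point $r$. By (F3) and Lemma 2.1, for $\eta\in C$ we have
$$c_q(\eta)\le c_r(\eta)\le c_p(\eta),$$
with equality throughout only if $q=r=p$.

Restricted duality identifies the same Ext groups with
$$\operatorname{Ext}_{A_{-\lambda}}\big(\Theta_q^{C,+}(-\lambda),\Theta_p^{C,-}(-\lambda)\big).$$
Indeed, both are the graded dual of $\operatorname{Tor}^A((\Theta_q^-)^*,\Theta_p^+)$. Since $-\lambda\notin\Sigma'$, the same argument gives $c_p(\eta)\le c_q(\eta)$. So $p=q$.

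For $p=q$, translate to $\lambda'$ and apply Lemma 2.2(2) with $M=\Theta_p^+(\lambda')$ and the sign $-$. Near $p$, the sheaf $\nabla_p^+$ is supported on $X_p^+$ with positive multiplicity. So the leading term of $\gamma_p$ at $z=1$ is a nonzero multiple of $(1-z)^d\prod a_i$. Hence some Ext group is nonzero. ∎

**Proposition 7.3.** Suppose that some $\eta\in C$ satisfies
$$|(c_p-c_q)(\eta-\operatorname{Re}\lambda)|<1\quad\text{for all }p,q.\tag{7.2}$$
Then $\lambda$ is dominant for both $(C,+)$ and $(C,-)$.

*Proof.* By symmetry, it suffices to treat the sign $+$. We may take $\eta$ generic.

*Step 1: subcategories independent of the chamber.* Fix $p$ and put
$$U^+=\{q:q\trianglelefteq^+p\},\qquad U^-=\{q:p\trianglelefteq^-q\},\qquad U(p)=U^+\cap U^-.$$
By Lemma 7.1, neither $\langle\Theta_q^{+}:q\in U^+\rangle$ nor $\langle\Theta^{-}_q:q\notin U^-\rangle$ depends on the chamber. By Lemma 7.2 and (H1), the objects of $\mathcal D^+$ that are left orthogonal to the second category form $\langle\Theta_q^+:q\in U^-\rangle$. Intersecting and using (H1) again, we find that
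$$\langle\Theta^{+}_q:q\in U(p)\rangle\ \text{ does not depend on the chamber.}\tag{7.3}$$

*Step 2: averaging.* Let $q\in U(p)$. Then $\kappa_p^+-\kappa_q^+$ and $\kappa_p^--\kappa_q^-$ are nonnegative integers, with mean $c_p(\lambda)-c_q(\lambda)$. There are two cases.

- If $q\sim p$, the mean is zero. So $\kappa_q^+=\kappa_p^+$.
- If $q\not\sim p$, both integers are positive, because $\lambda\notin\Sigma'$. So $c_p(\lambda)-c_q(\lambda)\ge1$, and (7.2) gives $c_q(\eta)<c_p(\eta)$.

*Step 3: comparing $C$ with $-C$.* Suppose that $\operatorname{RHom}_A(\Theta_p^{-C},\Theta_q^C)\ne0$, with both modules of sign $+$.

By (7.3), $\Theta_p^{-C}\in\langle\Theta^C_r:r\in U(p)\rangle$. By (H1), we have $q\le r$ on $X^C$ for some $r\in U(p)$. So
$$c_q(\eta)\le c_r(\eta)\le c_p(\eta).$$
Likewise $\Theta_q^C\in\langle\Theta_s^{-C}:s\in U(q)\rangle$, so $s\le p$ on $X^{-C}$ for some $s\in U(q)$. Since $-\eta\in-C$, this gives
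$$c_p(\eta)\le c_s(\eta)\le c_q(\eta).$$
All these inequalities are therefore equalities. Hence $q=r\in U(p)$ and $q\sim p$.

Work on $X^C$ and put $M_p=L\mathrm{Loc}\,\Theta_p^{-C}\in D^b(\mathcal G)$. By the dual of (H1), $M_p$ is generated by the $\Delta_q$ with $q\in U(p)$ and $q\sim p$. These standards are exceptional and mutually orthogonal. So $M_p$ is a direct sum of shifts of them.

*Step 4: dominance.* By Lemma 7.1, the $M_p$ generate $D^b(\mathcal G)$. So every $\Delta_q$ occurs, up to shift, as a summand of some $M_p$, with $q\in U(p)$ and $q\sim p$. By (7.3), $\Delta_q\in\langle\nabla_r:r\in U(p)\rangle$.

Suppose that $\operatorname{Ext}^1(\Delta_r,\Delta_q)\neq0$. By (H1), $r\in U(p)$ and $r<q$. In particular $r\not\sim p$. Step 2 gives
$$\kappa_q^+-\kappa_r^+=\kappa^+_p-\kappa_r^+\in\mathbb Z_{>0}.$$
By (H2), $\lambda$ is dominant. ∎

**Proof of Theorem A(1) and A(3).** Let $\lambda\notin\Sigma'$, and choose any $C$ with $\operatorname{Re}\lambda\in\overline C$. Then (7.2) holds for $\eta\in C$ close to $\operatorname{Re}\lambda$. Propositions 7.3 and 6.2 give (b), (c) and localization on $X^C$. This proves (3), and shows that (a) implies (b) and (c).

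Condition (c) clearly implies (a). Condition (b) implies (a) by Lemmas 6.1 and 6.3. The argument also shows that $\Sigma=\Sigma'$. ∎

## 8. The exceptional set is a hyperplane arrangement

We use a Shapovalov determinant argument.

**Lemma 8.1.** Fix $C$, and let $q\prec_{\lambda_0}p$ be a covering relation. Let $H$ be the hyperplane through $\lambda_0$ on which $c_p-c_q$ is constant. Then $q\prec_\lambda p$ for all $\lambda\in H$ near $\lambda_0$.

*Proof.* Translation preserves $\prec$. So we may assume that all $\lambda$ near $\lambda_0$ satisfy the hypothesis of Theorem B. Identify $\mathcal G$ with $\mathcal O_\lambda$. Its simple, standard and costandard objects are then $L_r(\lambda)$, the Verma modules $\Delta_r(\lambda)$, and $\Theta_r(\lambda)$.

The graded pieces of $A_P/A_PA_P^{>0}$ are finite over $\mathbb C[P]$. Their fibres are the graded pieces of $\bigoplus_r\Delta_r(\lambda)$, which have constant dimension. So they are vector bundles near $\lambda_0$. The idempotents of $B_P$, which is $\mathbb C[P]^I$ near $\lambda_0$, split off each Verma module. Thus in each degree, the canonical map $\Delta_p(\lambda)\to\Theta_p(\lambda)$ is a map of bundles of equal rank. Its image is $L_p(\lambda)$.

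For each $r$, consider the composition factors of the finite-dimensional $A^0$-modules $\Theta_s(\lambda_0)_{\kappa_r(\lambda_0)}$, for $s\in I$. Choose $u_r\in A_P^0$ acting by $1$ on $\varphi_r(\lambda_0)$ and by $0$ on all the other factors.

For $\lambda$ near $\lambda_0$ and $M\in\mathcal O_\lambda$, let $F_r(M)$ be the sum of the joint generalized eigenspaces of $(\xi,u_r)$ with eigenvalues in a small fixed neighbourhood of $(\kappa_r(\lambda_0),1)$. This functor is exact. Looking at the highest weight vector shows that $F_r(L_r(\lambda))\ne0$.

Any nonzero weight space of a simple module is a simple $A^0$-module, and it determines that module. So by continuity of eigenvalues,
$$\dim F_r(\Theta_s(\lambda))=[\Theta_s(\lambda_0):L_r(\lambda_0)].\tag{8.1}$$
In particular, $r\prec_\lambda s$ implies $r\prec_{\lambda_0}s$.

Now $F_q(\Delta_p(\lambda))\to F_q(\Theta_p(\lambda))$ is a holomorphic map of bundles of equal rank. The rank is positive, because $q\prec_{\lambda_0}p$ is a cover. The map is zero at $\lambda_0$. So its determinant vanishes on an analytic germ $Y$ through $\lambda_0$ of codimension at most one.

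For $\lambda\in Y$, some composition factor $L_r(\lambda)$ of $\Theta_p(\lambda)/L_p(\lambda)$ has $F_q(L_r(\lambda))\ne0$. Then $r\prec_\lambda p$. By (8.1),
$$q\preceq_{\lambda_0}r\prec_{\lambda_0}p.$$
So $r=q$, and $q\prec_\lambda p$ on $Y$.

It follows that $\kappa_p-\kappa_q$ is integer-valued on $Y$, hence constant near $\lambda_0$. Thus $Y\subset H$. By dimension, $Y$ is the whole germ of $H$. ∎

**Proof of Theorem A(2).** The set $\Sigma$ is Zariski closed. It is a proper subset of $P$, because $\Sigma=\Sigma'$ lies in the union of the hyperplanes $\kappa_p^\pm=\kappa_q^\pm$ with $p\not\sim q$.

Let $\lambda_0\in\Sigma$, and choose $C$ with $\operatorname{Re}\lambda_0\in\overline C$. By Proposition 6.2, $\lambda_0$ fails to be dominant for one of the signs, say $+$. So there is a cover $q\prec_{\lambda_0}p$ with $\kappa_p(\lambda_0)-\kappa_q(\lambda_0)\le0$.

By Lemma 8.1, dominance fails at all nearby points of a hyperplane $H$ through $\lambda_0$. Condition (7.2) holds at these points, so they lie in $\Sigma$ by Proposition 7.3. Since $\Sigma$ is closed, $H\subset\Sigma$. Thus $\Sigma$ is a finite union of hyperplanes.

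Let $H$ be one of them. By irreducibility, there are a sign $\epsilon$ and a pair $p\not\sim q$ with $\varphi_p^\epsilon=\varphi_q^\epsilon$ on all of $H$. Evaluating on $\xi$ gives $H=\{\kappa_p^\epsilon=\kappa_q^\epsilon\}$. This is the stated equation, and there are at most $N(N-1)$ such equations.

It remains to show that $H$ is parallel to a wall. Let $f$ be a $T$-invariant function on $X_P$ of $S$-weight $mn$, and let $a\in A_P^0$ lift it. Then $\varphi_p^\epsilon(a)$ is a polynomial of degree at most $m$, whose degree-$m$ part is $\zeta\mapsto f(p_\zeta)$. Homogeneous functions of other $S$-weights vanish on the fixed sections.

Hence, for $\zeta$ parallel to $H$, no invariant function separates the distinct fixed points $p_\zeta$ and $q_\zeta$. So the fibre of $X_P$ over $\zeta$ is not affine. By (F1), $H$ is parallel to a wall. ∎

**Proof of Corollary D.** If $\lambda\notin\Sigma$, the other three conditions hold by Theorems A and C.

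Conversely, each of those conditions implies derived localization, by Theorem C. Then $\mathcal O^+_\lambda$ and $\mathcal O_\lambda^-$ each have $N$ simple objects. The algebra $\operatorname{gr}B_\lambda^\pm$ is a quotient of $\mathbb C[X_0^T]$, so $\dim B_\lambda^\pm\le N$. Hence $B^\pm_\lambda\cong\mathbb C^N$. Lemma 6.3 gives $\lambda\notin\Sigma$. ∎
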